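\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title[Finite groups with polynomial invariants]{The finite linear groups with a polynomial ring of invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corA}{Corollary 1}
\newtheorem*{corB}{Corollary 2}
\theoremstyle{remark}
\newtheorem{example}{Example}

\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\Sg}{\mathfrak S}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\GO}{GO}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\begin{abstract}
We determine which finite linear groups, reducible or not, have a polynomial ring of invariants over a field of positive characteristic, and we compute the degrees of the generators. Such a group is generated by pseudo-reflections. The further conditions are that one module attached to each composition factor occurs in an explicit list, and that a weighted count of the pseudo-reflections attains an explicit upper bound. Checking them requires linear algebra only. The list consists of the irreducible modules of Kemper and Malle, two families of non-split modules, and one sporadic module in characteristic two.
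\end{abstract}
\maketitle

\section*{Introduction}
Let $G$ be a finite subgroup of $\GL(V)$, where $V$ has dimension $n$ over a field $k$ of characteristic $p>0$. The action, or the module $V$, is {\em coregular} when $k[V]^G$ is a polynomial algebra; the degrees of its homogeneous generators are then the {\em degrees} of the action. Neither notion is affected by extending the field, so we take $k$ algebraically closed. An element $\rho$ with $\rho-1$ of rank one is a {\em pseudo-reflection}, and a group generated by such elements is a {\em pseudo-reflection group}. We write $G_U$ for the pointwise stabilizer of a subspace $U$.

Serre showed that only pseudo-reflection groups can act coregularly. When $p\nmid|G|$ they all do, by the theorem of Chevalley, Shephard and Todd; see \cite{Benson}. The problem is to say which ones do in general. It was solved by Nakajima for $p$-groups over the prime field \cite{Nakajima}, and by Kemper and Malle for irreducible groups \cite{KM}. For groups without transvections Chen and Nan showed that it suffices that all point stabilizers be pseudo-reflection groups, cf.\ the introduction of \cite{Chen}.

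Other criteria exchange coregularity for a different property of invariant rings. Broer proved that an abelian or irreducible pseudo-reflection group acts coregularly as soon as $k[V]^G$ is a direct summand of $k[V]$ \cite{BroerA,BroerS}, and Chen recently proved this for $p$-groups \cite{Chen}. Braun's criterion for $p$-groups involves the Cohen--Macaulay property \cite{Braun}. Chen also proved the conjecture of Kemper and Malle, which reduces the problem to the case $V^G\ne0$, but gives no information in that case.

Here we give a criterion for all finite groups in which no ring of invariants has to be examined. It has two ingredients. The first is a list. We call a module {\em admissible} if it is irreducible and coregular (these are listed in \cite{KM}; see also \cite{DK} and \cite[Theorem 2]{BroerS}), or if it is one of the following.
\begin{itemize}
\item[(I)] The symmetric group $\Sg_m$ on the hyperplane $\sum x_i=0$ of $k^m$, where $p\mid m$ and $m\ge5$. The degrees are $2,3,\dots,m$. Let $\varepsilon$ be the largest power of $p$ dividing $m$.
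\item[(II)] The group $\GO_3(q)\simeq\SL_2(q)$ on $k^3$, where $q\ge4$ is even. The degrees are $2$, $q+1$, $q(q-1)/2$. Let $\varepsilon=2$.
\item[(III)] The group $\SU_4(2)$ on the non-split five-dimensional module having the natural module as a quotient, where $p=2$. The degrees are $3,4,9,10,24$. Let $\varepsilon=4$.
\end{itemize}
Each of (I)--(III) has a fixed line with irreducible quotient.

The second ingredient is an operation of linear algebra. A {\em flag} on $V$ is a chain $F=(F_0\subseteq F_1\subseteq\cdots)$ of subspaces of $V^*$ with union $V^*$; we put $F_{-1}=0$. Its {\em weights} are the numbers $p^j$, taken $\dim F_j/F_{j-1}$ times, and $|F|$ is their sum. The flag with $F_0=V^*$ is written $\one$. For a finite additive subgroup $B\subset V$ define a flag $F*B$ by
$$(F*B)_j=\Big\{l\in F_j;\ \ l^{p^j}+\sum_{i<j}l_i^{p^i}\text{ vanishes on $B$ for some }l_i\in F_i\Big\}.$$
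Repeated products are read from left to right. For a hyperplane $\Pi=\ker x$, let $m_\Pi$ be the part of $|G_\Pi|$ prime to $p$, and let $B_\Pi$ be the group of those $b\in\Pi$ for which $v\mapsto v+x(v)b$ lies in $G$. Put
$$\delta(G)=\sum_\Pi\big(m_\Pi-1+|\one*B_\Pi|-n\big).$$
This will turn out to be the degree of the different. If $G$ has no transvections it is the number of pseudo-reflections.

In the first section we descend along a composition series of $V$, using only the operation $*$ and intersections of subspaces. To each composition factor $W$ this attaches a {\em core}, which is either $W$ or a non-split extension of $W$ by a trivial module. If the core is admissible it also attaches $\dim W$ positive integers, and the descent continues. If all cores are admissible we get $n$ integers $d_1,\dots,d_n$, the {\em expected degrees}.

\begin{theorem}
Let $G<\GL(V)$ be a finite pseudo-reflection group, and fix a composition series of $V$.

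(i) If all cores are admissible, then $\delta(G)\le\sum_i(d_i-1)$.

(ii) The action is coregular if and only if all cores are admissible and $\delta(G)=\sum_i(d_i-1)$. In that case its degrees are $d_1,\dots,d_n$.
\end{theorem}

For $p$-groups the list plays no role, and we get a counterpart of Nakajima's theorem that is valid over every field.

\begin{corA}
Let $G$ be a $p$-group, upper triangular in the basis $v_1,\dots,v_n$. Put $B_i=\{gv_i-v_i;\ g\in G\text{ fixes }v_1,\dots,v_{i-1}\}$ and $F=\one*B_n*\cdots*B_2$. Then $\delta(G)\le|F|-n$, with equality if and only if the action is coregular. In that case the degrees are the weights of $F$.
\end{corA}

\begin{corB}
An irreducible linear group is induced on a composition factor of some coregular module if and only if it acts coregularly, or is $\Sg_m$ acting on the irreducible quotient of {\rm(I)}, or is $\SU_4(2)$ acting on its natural module.
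\end{corB}

The classification of irreducible pseudo-reflection groups enters the proof only through Proposition~\ref{cores}, and Corollary~1 does not depend on it. Two tools are taken from earlier work: translation by fixed vectors, as in \cite{Nakajima,BroerA}, and induction through algebras generated by $p$-th powers of linear forms, which Braun \cite{Braun} and Chen \cite{Chen} used for $p$-groups.

\section{Flags, cores and expected degrees}
Let $F$ be a flag on $V$. We write $k[F]$ for the subalgebra of $k[V]$ generated by the $l^{p^j}$ with $l\in F_j$. If $y_1,\dots,y_n$ is a basis adapted to $F$, with weights $q_1,\dots,q_n$, then $k[F]=k[y_1^{q_1},\dots,y_n^{q_n}]$. We have
\begin{equation}\label{weights}
\log_p\prod_i q_i=\sum_{j\ge0}\codim F_j,\qquad |F|=n+\sum_{j\ge0}(p^{j+1}-p^j)\codim F_j.
\end{equation}
Restricting linear forms to a subspace $U$ gives a flag $F|U$. If $B\subset U$, then $(F*B)|U=(F|U)*B$.

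\begin{lemma}\label{flags}
(i) $F*B$ is a flag, and the product of its weights is at most $|B|$ times that of $F$.

(ii) If $B$ is an $\F_q$-subspace and $F_{a-1}$ vanishes on $B$, then $(F*B)_j$ vanishes on $B$ whenever $p^j<p^aq$.

(iii) Let $T\subseteq k[V]$ be a graded subalgebra, stable under all translations, over which $k[V]$ is integral. Then $T=k[F]$ for a flag $F$.
\end{lemma}

\begin{proof}
(i) Taking $p$-th powers shows $(F*B)_j\subseteq(F*B)_{j+1}$. Let $M_j$ be the space of functions on $B$ spanned by the $l^{p^i}$ with $l\in F_i$ and $i\le j$. These functions are additive, so $\dim M_j\le\log_p|B|$. The semilinear surjection $F_j\to M_j/M_{j-1}$, $l\mapsto l^{p^j}$, has kernel $(F*B)_j$. Now use (\ref{weights}).

(ii) We may assume $j\ge a$. Suppose $\sum_{i\le j}l_i^{p^i}$ vanishes on $B$, with $l_i\in F_i$, and let $b\in B$. The polynomial $\sum_{a\le i\le j}l_i(b)^{p^i}t^{p^{i-a}}$ vanishes on $\F_q$ and has degree less than $q$. So $l_j(b)=0$.

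(iii) This goes back to Hironaka \cite{Hironaka}; the proof is short. Put $F_j=\{l;\ l^{p^j}\in T\}$. These powers generate a subalgebra $T'=k[y_i^{q_i};\ q_i<\infty]$, for a suitable basis $y_i$ and $q_i\in\{1,p,p^2,\dots,\infty\}$. Suppose $f\in T\setminus T'$ is homogeneous of least degree. We may assume that none of its monomials lies in $T'$. If $y^\beta$ is one of them, some $\beta_i$ has a non-zero digit in base $p$ at a place $p^s<q_i$. The Hasse derivative of $f$ corresponding to the monomial $y^\beta/y_i^{p^s}$ lies in $T$ and involves $y_i^{p^s}$, so it is not in $T'$. By minimality $y^\beta=y_i^{p^s}$. Hence $f$ is the $p^s$-th power of a linear form, and $f\in T'$, a contradiction. So $T=T'$, and all $q_i$ are finite by integrality.
\end{proof}

We now describe one {\em step} of the descent. Its input is a pseudo-reflection group $G<\GL(V)$, a $G$-stable flag $F$, and a maximal submodule $U$. Put
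$$W=V/U,\quad w=\dim W,\quad H=G_U,\quad K=\ker(G\to\GL(W)),\quad A=H\cap K.$$
A pseudo-reflection $\rho\in G$ lies in $K$ if $(\rho-1)V\subseteq U$. Otherwise it lies in $H$, because $(\rho-1)U\subseteq U\cap(\rho-1)V=0$. So $G=HK$. Therefore $\Gamma=G/H=K/A$ is a pseudo-reflection group on $U$. Likewise $L=H/A=G/K$ is irreducible on $W$, and is generated by the images of the pseudo-reflections in $H$.

An irreducible representation of a finite group over $k$ can be written over the finite field $\F_q$ generated by its traces. So there is a basis $x_1,\dots,x_w$ of $W^*=U^\perp$ in which the image of $\F_pH$ in $\operatorname{End}(W)$ is the full matrix ring over $\F_q$. The map $a\mapsto a-1$ identifies $A$ with a subgroup of $\operatorname{Hom}(W,U)$. Since $A$ is normal in $H$, this subgroup is a right module for the matrix ring. Hence there is a finite $\F_q$-subspace $B\subset U$ with
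\begin{equation}\label{A}
A=\Big\{v\mapsto v+\sum_{i=1}^wx_i(v)b_i;\ \ b_1,\dots,b_w\in B\Big\}.
\end{equation}
Let $kB$ be the linear span of $B$, let $[H,V]=\sum_{h\in H}(h-1)V$, and put
\begin{equation}\label{E}
E=(F|U)*\underbrace{B*\cdots*B}_{w},\qquad Z=U\cap[H,V]\supseteq kB.
\end{equation}
Let $e$ be the least integer with $W^*\subseteq F_e$. By irreducibility $F_{e-1}\cap W^*=0$. As $(h-1)V^*\subseteq W^*$ for $h\in H$, the forms in $F_{e-1}$ are $H$-invariant, that is, they vanish on $[H,V]$.

The step is {\em ordinary} if every form in $F_e$ that vanishes on $B$ also vanishes on $Z$. This is so when $W$ is trivial, since then $H=A$. The {\em core} of an ordinary step is the $L$-module $C=W$. If it is admissible, with degrees $c_1,\dots,c_w$, the output of the step is the multiset $D=\{p^ec_1,\dots,p^ec_w\}$ and the flag $F'=E$ on $U$.

Otherwise the step is {\em exceptional}, and we fix $y\in F_e$ vanishing on $B$ but not on $Z$. Now the {\em core} is the $L$-module $C=[H,V]/kB$. Since $V=[H,V]+U$, we have $[L,C]=C$, and $Z/kB\neq0$ is a trivial submodule with quotient $W$. If $C$ is admissible it is one of (I)--(III); write its degrees as $\varepsilon,c_1,\dots,c_w$. The output is then $D=\{p^ec_1,\dots,p^ec_w\}$ and the flag
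$$F'_j=E_j\cap Z^\perp\ \text{ if }p^j<p^e\varepsilon,\qquad F'_j=E_j\ \text{ otherwise}.$$

For an admissible core let $\delta_C$ be the sum of its degrees minus its dimension. We write $\Sigma D$ for the sum of the members of $D$.

\begin{lemma}\label{count}
Suppose the core is admissible. Then $E$ and $F'$ are $\Gamma$-stable, and
$$wp^e+|E|+p^e\delta_C=\Sigma D+|F'|.$$
In the exceptional case $k[E]$ has rank $\varepsilon$ over $k[F']$.
\end{lemma}

\begin{proof}
The group $K$ normalizes $A$ and $H$ and fixes the $x_i$. So it preserves $B$ and $Z$, which gives the first claim. The formula is immediate for an ordinary step.

For an exceptional step $Z/kB$ is a line, and $\varepsilon\le q^w$ by inspection of the list. By Lemma~\ref{flags}(ii), used $w$ times, $E_j$ vanishes on $B$ if $p^j<p^e\varepsilon$. It vanishes on $Z$ if $j<e$, and contains $y|U$ if $j\ge e$. So $F'_j$ has codimension one in $E_j$ if $p^e\le p^j<p^e\varepsilon$, and equals $E_j$ otherwise. By (\ref{weights}) the rank is $\varepsilon$ and $|F'|=|E|+p^e(\varepsilon-1)$. The formula follows.
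\end{proof}

Given a composition series of $V$, perform the step with $F=\one$ and $U$ the largest proper term. Repeat it with $(\Gamma,U,F')$ in place of $(G,V,F)$, and so on, stopping if a core is not admissible. If all cores are admissible, the {\em expected degrees} are the members of the multisets $D$ so obtained.

\section{The different under restriction}
Polynomial algebras are positively graded, with generators of any degrees. Let a finite group $\Gamma$ act faithfully on a polynomial algebra $P$, preserving degrees. The {\em different} $\theta=\theta(P,\Gamma)$ is the homogeneous semi-invariant, unique up to a scalar, such that
$$\{z\in\Frac P;\ \Tr^\Gamma(zP)\subseteq P\}=\theta^{-1}P,\qquad\text{where }\Tr^\Gamma=\sum_{\gamma\in\Gamma}\gamma.$$
Let $\delta(P,\Gamma)$ be its degree. We use the following standard facts, cf.\ \cite{Benson,Broer2005,DK}.
\begin{itemize}
\item[(a)] The exponent in $\theta$ of a prime of height one is unchanged when $\Gamma$ is replaced by the inertia group of that prime. If $N$ is normal and $P^N$ is polynomial, then $\delta(P,\Gamma)=\delta(P,N)+\delta(P^N,\Gamma/N)$.
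\item[(b)] The product of the degrees of a homogeneous system of parameters of $P^\Gamma$ is at least $|\Gamma|$ times the product of the degrees of $P$. Equality holds if and only if the system generates $P^\Gamma$. Then $\theta$ is its Jacobian, so the sum of the degrees of $P^\Gamma$ exceeds that of $P$ by $\delta(P,\Gamma)$.
\item[(c)] $P^\Gamma$ is polynomial if and only if $P$ is projective, equivalently free, over it. There are then homogeneous bases $(a_i)$, $(b_i)$ of $P$ that are dual for the form $\Tr^\Gamma(ab/\theta)$. They satisfy
\begin{equation}\label{dual}
\sum_ia_ib_i=\theta,\qquad\sum_ia_i\gamma(b_i)=0\quad(\gamma\ne1).
\end{equation}
\end{itemize}

\begin{lemma}\label{sub}
Let $Q\subseteq P$ be a $\Gamma$-stable graded polynomial subalgebra with $Q^\Gamma$ polynomial, and let $N$ be the kernel of the action on $Q$. Then
$$\delta(P,\Gamma)\le\delta(P,N)+\delta(Q,\Gamma/N).$$
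If $N=1$, equality holds if and only if $P=Q\cdot P^\Gamma$, and then $P^\Gamma$ is polynomial.
\end{lemma}

\begin{proof}
Write $\theta_Q=\theta(Q,\Gamma/N)$ and take dual bases $a_i,b_i$ of $Q$. By (\ref{dual}),
$$\theta_Q\Tr^N(z)=\sum_ia_i\Tr^\Gamma(b_iz)\qquad(z\in\Frac P).$$
Taking $z=f/\theta$ with $f\in P$, we get $\theta_Q/\theta\in\theta(P,N)^{-1}P$. This gives the inequality. If $N=1$ and $\theta_Q=\theta$, the same formula shows that the $|\Gamma|$ elements $a_i$ generate $P$ over $P^\Gamma$, so they form a basis. Conversely, if $P=Q\cdot P^\Gamma$ then $\Tr^\Gamma(P/\theta_Q)\subseteq P$, so $\theta_Q$ divides $\theta$.
\end{proof}

The next proposition drives the induction. It is similar in form to the criterion of Abe and Yoshinaga for the freeness of a hyperplane arrangement \cite{AY}.

\begin{proposition}\label{restriction}
Let $P\to\bar P$ be a $\Gamma$-equivariant graded surjection of polynomial algebras, with kernel $I$, and suppose $\Gamma$ is faithful on $\bar P$.

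(i) $\delta(P,\Gamma)\le\delta(\bar P,\Gamma)$.

(ii) $P^\Gamma$ is polynomial if and only if $\bar P^\Gamma$ is polynomial and equality holds in (i). In that case $P^\Gamma\to\bar P^\Gamma$ is surjective, and the degrees of $P^\Gamma$ are those of $\bar P^\Gamma$ together with the degrees of the minimal generators of $I$.
\end{proposition}

\begin{proof}
(i) The inertia group of a prime contained in $I$ acts trivially on $\bar P$, so it is trivial. Hence $\theta\notin I$ by (a). Reduction modulo $I$ gives $\Tr^\Gamma(\bar P/\bar\theta)\subseteq\bar P$. So $\theta(\bar P,\Gamma)=c\bar\theta$ with $c\in\bar P$.

(ii) Suppose $P^\Gamma$ is polynomial. Reducing (\ref{dual}) modulo $I$ gives
$$z=\sum_i\bar a_i\Tr^\Gamma(\bar b_iz/\bar\theta)\qquad(z\in\Frac\bar P).$$
Taking $z\in\bar P$ shows that $\bar P$ is projective over $\bar P^\Gamma$. Taking $z=1/c$ shows that $1/c\in\bar P$, so $c$ is a scalar.

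Conversely, suppose $\bar P^\Gamma$ is polynomial and $c=1$. Put $T(f)=\Tr^\Gamma(f/\theta)$. This map induces the corresponding map $\bar P\to\bar P^\Gamma$, which is surjective by (c). So $P^\Gamma\to\bar P^\Gamma$ is surjective.

The ideal $I$ is generated by part of a system of variables of $P$, so $I^2$ is $I$-primary. Lift dual bases of $\bar P$ to homogeneous $a_i,b_i\in P$. Then (\ref{dual}) holds up to error terms $r_\gamma\in I$. For $f\in I$ we get
$$\sum_ia_iT(b_if)-f=\sum_\gamma r_\gamma\,\gamma(f/\theta)\in P\cap\theta^{-1}I^2=I^2.$$
Each $T(b_if)$ is an invariant in $I$. By Nakayama's lemma $I$ is minimally generated by homogeneous invariants. Add to these lifts of the generators of $\bar P^\Gamma$. We obtain a system of parameters, and by (b) it generates $P^\Gamma$.
\end{proof}

\section{Groups acting trivially on a quotient}
In this section $G<\GL(V)$ is any finite group and $F$ is a $G$-stable flag. We abbreviate $\delta(k[F],G)$ to $\delta(F,G)$. Serre's theorem on stabilizers extends to $k[F]$ with the usual proof.

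\begin{lemma}\label{serre}
If $k[F]^G$ is polynomial, so is $k[F]^{G_U}$ for every subspace $U$.
\end{lemma}

\begin{proof}
The closed points of $\operatorname{Spec}k[F]$ are the vectors of $V$. Choose $v\in U$ with stabilizer $G_U$. The extension $k[F]^G\subseteq k[F]^{G_U}$ is \'etale at the image of $v$, so $k[F]^{G_U}$ is regular there. Translation by $v$ preserves $k[F]$ and commutes with $G_U$. So the graded algebra $k[F]^{G_U}$ is also regular at the origin.
\end{proof}

Let $H$ fix $U$ pointwise. We say that $k[F]^H$ has {\em type} $(D,F')$ if it is polynomial, its image in $k[U]$ is $k[F']$, and its degrees are the members of $D$ together with the weights of $F'$.

\begin{lemma}\label{descent}
Let $U$ be a submodule, let $H=G_U$, and suppose $k[F]^H$ has type $(D,F')$. Then $F'$ is $G$-stable and
$$|F|+\delta(F,G)\le\Sigma D+|F'|+\delta(F',G/H).$$
The algebra $k[F]^G$ is polynomial if and only if equality holds and $k[F']^{G/H}$ is polynomial. It then maps onto $k[F']^{G/H}$, and its degrees are those of $k[F']^{G/H}$ together with $D$.
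\end{lemma}

\begin{proof}
Apply Proposition~\ref{restriction} to $k[F]^H\to k[F']$. By (a) and (b), $\delta(k[F]^H,G/H)=\delta(F,G)-\delta(F,H)$ and $|F|+\delta(F,H)=\Sigma D+|F'|$.
\end{proof}

Part (i) of the following proposition makes explicit a theorem of Landweber and Stong \cite{LS} and its extension by Braun \cite[\S2]{Braun}.

\begin{proposition}\label{hyperplane}
(i) Let $\Pi=\ker x$ be a hyperplane and let $e$ be least with $x\in F_e$. Then $k[F]^{G_\Pi}$ has type $(\{m_\Pi p^e\},(F|\Pi)*B_\Pi)$.

(ii) We have $\delta(F,G)=\sum_\Pi\delta(F,G_\Pi)$ and $\delta(\one,G)=\delta(G)$. If $F'$ is a $G$-stable flag with $F'_j\subseteq F_j$ for all $j$, then $\delta(F,G)\le\delta(F',G)$.

(iii) Let $K$ be a finite group preserving $F$ and a subspace $U$, and acting trivially on $V/U$. Suppose that $F_{e-1}\cap U^\perp=0$ and $U^\perp\subseteq F_e$, and that $A=K_U$ has the form (\ref{A}) for a basis $x_1,\dots,x_w$ of $U^\perp$. Define $E$ by (\ref{E}). Then
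$$|F|+\delta(F,K)\le wp^e+|E|+\delta(E,K/A),$$
and $k[F]^K$ is polynomial if and only if equality holds and $k[E]^{K/A}$ is polynomial. If $k[F]^A$ is polynomial, it has type $(\{p^e,\dots,p^e\},E)$.
\end{proposition}

\begin{proof}
(i) Write $m=m_\Pi$ and $B=B_\Pi$. The group $G_\Pi$ is the semidirect product of its group of transvections, of order $|B|$, and a cyclic group $\langle\rho\rangle$ of order $m$. There is a complement $Y$ of $kx$ in $V^*$ with $F_j=(F_j\cap kx)\oplus(F_j\cap Y)$ for all $j$: take the fixed space of $\rho$ if $m>1$, and use an adapted basis containing $x$ otherwise. Identify $Y$ with $\Pi^*$.

The forms in $F_{e-1}$ vanish on $B$, since $F_{e-1}$ is stable and does not contain $x$. Let $l\in((F|\Pi)*B)_j$. Then $l^{p^j}+\sum_{e\le i<j}l_i^{p^i}$ vanishes on $B$ for some $l_i\in F_i\cap Y$. So
$$l^{p^j}+\sum_{e\le i<j}l_i^{p^i}x^{p^j-p^i}\in k[F]$$
is fixed by the transvections. Its average over $\langle\rho\rangle$ is a $G_\Pi$-invariant restricting to $l^{p^j}$. Let $l$ run through a basis adapted to $(F|\Pi)*B$, and add the invariant $x^{mp^e}$. This gives a system of parameters, which generates $k[F]^{G_\Pi}$ by Lemma~\ref{flags}(i) and (b).

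(ii) The extension $k[F]\subseteq k[V]$ is purely inseparable. So the primes of height one with non-trivial inertia group correspond to reflecting hyperplanes $\Pi$, and the inertia groups are the $G_\Pi$. The first formula follows from (a), and the second from (i) and (b). For the inequality, apply Lemma~\ref{sub} to $k[F']\subseteq k[F]$ and each $G_\Pi$.

(iii) Use induction on $w$, the case $w=0$ being trivial. Let $\Pi=\ker x_w$. The group $K_\Pi$ lies in $A$, so it consists of the maps $v\mapsto v+x_w(v)b$ with $b\in B$. By (i), $k[F]^{K_\Pi}$ has type $(\{p^e\},(F|\Pi)*B)$. The group $K/K_\Pi$ on $\Pi$ and the flag $(F|\Pi)*B$ satisfy our hypotheses with $w-1$ in place of $w$, and with the same $e$, $B$ and $E$. Now apply Lemma~\ref{descent}. The same induction for $K=A$ gives the last statement.
\end{proof}

\section{Non-split cores}
We quote two results. The first is read off from the classification of irreducible pseudo-reflection groups by Kantor, Wagner, Zalesski\u\i\ and Sere\v zkin, for which see \cite{KM}. Let $L\ne1$ be a finite irreducible pseudo-reflection group on $W=k^w$ with no non-trivial normal subgroup of order prime to $p$. Then one of the following holds.
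\begin{itemize}
\item $L$ is $\Sg_m$ ($m\ge5$) or the Weyl group $W(E_6)$, and $W$ is the non-trivial composition factor of the root lattice modulo $p$.
\item $L$ has a normal subgroup $N$ equal to $\SL_w(q)$, $\Symp_w(q)$, $\SU_w(q)$ or $\Omega_w^{(\pm)}(q)$ in its natural representation. In the last case $L\le\GO_w^{(\pm)}(q)$.
\end{itemize}
(The imprimitive groups have a non-trivial normal diagonal subgroup, and the remaining exceptional groups contain non-trivial scalars.)

The second concerns these classical groups $N$; see \cite{JP} and the table in \cite[\S6]{MS}. The group $H^1(N,W^*)$ vanishes unless $N$ is $\Symp_{2r}(q)$ with $q$ even and $(r,q)\ne(1,2)$, or one of
$$\SL_3(2),\quad\SU_4(2),\quad\Omega_3(5),\quad\Omega_4^-(3),\quad\Omega_5(3),\quad\Omega_6^+(2).$$
For these symplectic groups and for $\SU_4(2)$ it has dimension one.

\begin{proposition}\label{cores}
Let $L<\GL(C)$ be a finite pseudo-reflection group with $[L,C]=C$. Suppose $C_0\ne0$ is a trivial submodule such that $W=C/C_0$ is irreducible and faithful.

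(i) $C_0$ is a line. Let $y$ be a linear form that does not vanish on it.

(ii) Either $p=2$ and $y^2+\varphi$ is invariant for some quadratic form $\varphi$ on $W$; or the pointwise stabilizer of each reflecting hyperplane of $W$ has order two, and its generator is a pseudo-reflection on $C$.

(iii) $C$ is coregular if and only if it is one of {\rm(I)--(III)}. The degrees are as listed, and $k[C]^L$ restricts onto $k[y^\varepsilon]\subset k[C_0]$.
\end{proposition}

\begin{proof}
There is no non-zero invariant linear form on $C$, so $C_0^*$ embeds in $H^1(L,W^*)$. A non-trivial normal subgroup $N$ has no fixed vector in $W^*$, so $H^1(L,W^*)$ embeds in $H^1(N,W^*)$. In particular $p$ divides $|N|$, so $L$ contains no non-trivial scalar and the quoted results apply.

For the four orthogonal groups displayed above, the pseudo-reflection groups without non-trivial scalars between $\Omega$ and $\GO$ are $\Sg_5$, $\Sg_6$, $W(E_6)$ and $\Sg_8$ respectively. In the other three cases the normalizer of $N$ in $\GL(W)$ is $k^\times N$, so $L=N$. Thus $L$ is one of
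$$\Sg_m,\quad W(E_6),\quad\SL_3(2),\quad\SU_4(2),\quad\Symp_{2r}(q)\ \ (q\text{ even}).$$
In the first four cases the pseudo-reflections on $W$ form a single conjugacy class of involutions, with distinct hyperplanes. So all of them are pseudo-reflections on $C$.

Suppose $L$ is generated by $s$ pseudo-reflections $\rho$ of $C$. The cocycles coming from $C_0^*$ satisfy $c(\rho)\in(\rho-1)W^*$ for each of them. All cocycles with this property form a space of dimension at most $s$, which contains the $w$-dimensional space of coboundaries. We can take $s=m-1$, $6$ and $3$ for $\Sg_m$, $W(E_6)$ and $\SL_3(2)$. This excludes $\SL_3(2)$. In the other two cases it shows that $w=s-1$, that $C_0$ is a line, and that $C$ is unique. So $C$ is (I), or the root lattice of $E_6$ modulo $3$.

For $\SU_4(2)$ and $\Symp_{2r}(q)$ the cohomology is one-dimensional, so again $C_0$ is a line and $C$ is unique. In the symplectic case $C$ is the natural module of $\GO_{2r+1}(q)$, with invariant form $y^2+\sum x_ix_{r+i}$. This proves (i) and (ii). For (iii) we go through the modules found.

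\smallskip\noindent{\em Symmetric groups.}
By (b) the elementary symmetric functions of degrees $2,\dots,m$ generate the invariants. At $(t,\dots,t)$ they take the values $\binom mit^i$, and these generate $k[t^\varepsilon]$.

\smallskip\noindent{\em The group $W(E_6)$, $p=3$.}
If $C$ were coregular, its six degrees would have product $51840$ and sum $36+6=42$. There is no linear invariant. In suitable coordinates on $W$, both $\sum x_i^2$ and $\sum x_i^4$ are invariant, and the second is not a multiple of the square of the first. Reducing a primitive integral invariant of degree five gives a non-zero quintic invariant. So three of the degrees are $2$, $a$ and $b$, with $a\in\{2,4\}$ and $b\in\{3,5\}$. The product of all six is then at most $2ab\,((40-a-b)/3)^3<51840$, a contradiction.

\smallskip\noindent{\em The groups $\GO_{2r+1}(q)$.}
Let $r=1$. Take the invariants $y^2+x_1x_2$, $x_1x_2^q+x_1^qx_2$, and the product of the $q(q-1)/2$ forms $y+ax_1+bx_2$ over $\F_q$ whose kernels are anisotropic planes. The common zeros of the first two are the multiples of the singular $\F_q$-vectors, on which the third vanishes only at $0$. The product of the degrees is $q(q^2-1)=|L|$, so we get (II). The case $(r,q)=(2,2)$ is (I) with $m=6$.

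The remaining cases are not coregular. By Lemma~\ref{serre}, applied to non-degenerate subspaces, it is enough to treat $r=2$, $q\ge4$ and $r=3$, $q=2$. The pointwise stabilizer of $x_1=\dots=x_r=0$ has order $q^{r(r+1)/2}$ and fixes the forms $x_1,\dots,x_r$. It has $(q^r-1)/(q-1)$ reflecting hyperplanes. For each of them $B_\Pi$ has the form $\{(\lambda,\lambda^2);\ \lambda\in\F_q\}$, which by (\ref{weights}) contributes $q/2$ to $\delta$. If this stabilizer acted coregularly, its other $r+1$ degrees would be powers of two with
$$\text{product }\ q^{r(r+1)/2}\qquad\text{and sum }\ r+1+\frac q2\cdot\frac{q^r-1}{q-1}.$$
For $r=3$, $q=2$ this is impossible, as $(11/4)^4<64$. For $r=2$ the sum is odd, so one degree is $1$, and the other two have sum $2+q/2+q^2/2$. This is a sum of two powers of two only for $q=4$, and then $4\cdot8\ne q^3$.

\smallskip\noindent{\em The group $\SU_4(2)$.}
Take coordinates $x_1,\dots,x_4,y$ and put $s=\sum x_i$. Let $L'$ be generated by the permutations of the $x_i$, the diagonal matrices over $\F_4$ of determinant one in the $x_i$, and the transvection
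$$\tau:\ x_i\mapsto x_i+s,\quad y\mapsto y+s.$$
It is a pseudo-reflection group with no invariant linear form. On the span of the $x_i$ it induces a subgroup of $\SU_4(2)$ containing all $45$ transvections, namely the $18$ monomial ones and $27$ conjugates of $\tau$. So $L'$ maps onto $\SU_4(2)$, and $\sum x_i^3$, $\sum x_i^9$ and $\sum x_i^{33}$ are invariant.

Let $c_1,\dots,c_4$ be the elementary symmetric functions of the $x_i^3$, and let $\pi=x_1x_2x_3x_4$. Put
$$f_3=c_1,\quad f_4=y^4+c_1y+\pi,\quad f_9=c_1c_2+c_3,\quad f_{10}=f_9y+\pi(c_2+c_1^2).$$
Here $f_4$ is Burkhardt's quartic modulo $2$. The forms $f_3$ and $f_9=\sum x_i^9+f_3^3$ are invariant, and for $f_4$ and $f_{10}$ only $\tau$ has to be checked. Set $s=1$, $a=\sum_{i<j}x_ix_j$ and $g=c_1+1$. Then $\tau a=a+1$, $\tau\pi=\pi+g$, and
$$c_2=a^3+ag+g^2+(a+1)\pi,\qquad c_3=(a+g)^3+a(a+g)\pi+\pi^2.$$
So $\tau f_4=f_4$. Also $f_9$ and $(\tau-1)\big(\pi(c_2+c_1^2)\big)$ both equal
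$$\pi^2+(a^2+a+c_1)\pi+g(a^3+a^2+a)+g^2,$$
so $\tau f_{10}=f_{10}$. Next, Newton's identities give
\begin{align*}
\textstyle\sum x_i^{33}&\equiv c_1^{11}+c_1c_4(c_2+c_1^2)^3&&\pmod{f_9},\\
\textstyle\sum x_i^{33}&\equiv c_3(c_2^4+c_2^2c_4+c_4^2+c_2c_3^2)&&\pmod{c_1}.
\end{align*}
As $c_4=\pi^3$, the first congruence shows that
$$f_{24}=\Big(\sum x_i^{33}+f_3^{11}+f_3f_{10}^3\Big)\Big/f_9$$
is an invariant polynomial. By the second, at a common zero of the five invariants we have
$$c_1=c_3=\pi c_2=c_2^4+c_2^2c_4+c_4^2=0.$$
So all $c_i$ vanish there, then all $x_i$, and then $y$. The five invariants therefore form a system of parameters. The product of their degrees is $25920=|\SU_4(2)|$. By (b), $L'\simeq\SU_4(2)$ and they generate its invariants. This is (III), and the restriction to the fixed line is $k[y^4]$.
\end{proof}

\section{The pointwise stabilizer of a maximal submodule}
We return to the notation of a step. Put $Q_0=k[x_1^{p^e},\dots,x_w^{p^e}]$. Let $Q=Q_0$ if the step is ordinary, and $Q=Q_0[y^{p^e}]$ if it is exceptional. This is an $H$-stable subalgebra of $k[F]^A$. By Proposition~\ref{cores}(i), applied to $[H,V]/kB$, we always have $\dim Z/kB\le1$. So $Q$ is identified with the algebra of $p^e$-th powers in $k[C]$. In particular, if the core is admissible then $Q^L$ is polynomial and $\delta(Q,L)=p^e\delta_C$.

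\begin{lemma}\label{low}
Every $f\in k[F]^A$ of degree less than $p^eq^w$ is invariant under translation by $kB$.
\end{lemma}

\begin{proof}
Let $b\in B$. Since $F_{e-1}$ vanishes on $b$, the function $f(v+tb)$ is a polynomial in $t^{p^e}$ of degree less than $q^w$. By (\ref{A}) it equals $f(v)$ for all $t\in\sum_i\F_qx_i(v)$. For general $v$ these are $q^w$ distinct values, so it is constant in $t$.
\end{proof}

\begin{proposition}\label{layer}
Put $R=k[F]^H$. The following are equivalent.

(i) $R$ is polynomial.

(ii) The core is admissible, $k[F]^A$ is polynomial, and $k[F]^A=Q\cdot R$.

(iii) The core is admissible and $R$ has type $(D,F')$, the output of the step.
\end{proposition}

\begin{proof}
Clearly (iii) implies (i).

\smallskip\noindent(i)$\Rightarrow$(ii).
If $W$ is trivial then $H=A$ and there is nothing to prove. So let $W$ be non-trivial. Then $Z^\perp=W^*\oplus(V^*)^H$, and this space has codimension at most one in $B^\perp$. If $Z=kB$, put $S=Q_0$. Otherwise let $e'\ge e$ be least such that $F_{e'}$ contains a form $y\in B^\perp\setminus Z^\perp$, and put $S=Q_0[y^{p^{e'}}]$. The step is exceptional exactly when $Z\ne kB$ and $e'=e$, and then we may take $S=Q$.

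Each $F_j\cap B^\perp$ is the direct sum of $F_j\cap(V^*)^H$ and one of $0$, $W^*$, $W^*+ky$. Hence the elements of $k[F]$ invariant under translation by $kB$ form a tensor product $S\otimes T$, where $T$ is a polynomial algebra on powers of $H$-invariant forms. By Lemma~\ref{low}, $R$ and $S^L\otimes T$ agree in degrees less than $p^eq^w$.

For a graded algebra $M$, let $M^\flat$ be the subalgebra generated by its elements of degree less than $p^eq^w$. We get $R^\flat=(S^L)^\flat\otimes T^\flat$. Since $R$ and $T$ are polynomial, $R^\flat$ and $T^\flat$ are generated by some of their variables. So
$$R=(S^L)^\flat[g_1,\dots,g_r],$$
with homogeneous $g_i$ that are algebraically independent over $(S^L)^\flat$. It follows that $(S^L)^\flat$ is a polynomial algebra and is algebraically closed in $R$.

The Dickson invariants of $\GL_w(\F_q)$ have degrees $q^w-q^i$, so their $p^e$-th powers lie in $(S^L)^\flat$. Therefore $(S^L)^\flat$ contains $Q_0^L$. According as its transcendence degree is $w$ or $w+1$, it equals $S_1^L$ with $S_1=Q_0$ or $S_1=S$. The polynomial algebra $S_1[g_1,\dots,g_r]$ lies between $R$ and $k[F]^A$, and has rank $|L|$ over $R$. Being normal, it equals $k[F]^A$. We have shown:
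$$S_1^L\text{ and }k[F]^A\text{ are polynomial, and }k[F]^A=S_1\cdot R.$$

Suppose the step is exceptional. If $S_1=Q_0$, then comparing terms of degree $p^e$ shows that $y+x$ is $H$-invariant for some $x\in W^*$. This is impossible, as $y+x$ does not vanish on $Z$. So $S_1=Q$. The core is therefore coregular, and admissible by Proposition~\ref{cores}(iii).

Suppose the step is ordinary. If $S_1=Q_0$ we are done. Otherwise $e'>e$ and $S^L$ is polynomial, and we apply Proposition~\ref{cores}(ii) to $[H,V]/kB$. In its first case $S=Q_0[z]$, with $z=(y^2+\varphi)^{2^{e'-1}}$ invariant. So $S^L=Q_0^L[z]$, whence $Q_0^L$ is polynomial and $k[F]^A=Q_0\cdot R$, as required.

The second case cannot occur. Indeed, put $\tilde S=Q_0[y^{p^e}]$. For each reflecting hyperplane $\Pi$ the group $L_\Pi$ has order two, and Lemma~\ref{sub} with Proposition~\ref{hyperplane}(i) gives
$$p^e=\delta(\tilde S,L_\Pi)\le\delta(S,L_\Pi)\le\delta(Q_0,L_\Pi)=p^e.$$
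So $\delta(\tilde S,L)=\delta(S,L)$, and $\tilde S=S\cdot\tilde S^L$ by Lemma~\ref{sub}. In degree $p^e$ this again makes some $y+x$ invariant, a contradiction.

\smallskip\noindent(ii)$\Rightarrow$(iii).
By Proposition~\ref{hyperplane}(iii) and (b), $k[F]^A$ is generated by the $x_i^{p^e}$ and any homogeneous lifts of a system of variables of $k[E]$. In the exceptional case $y|U\in E_e\setminus E_{e-1}$, so $y^{p^e}$ can be taken as one of the lifts. In both cases, then, $k[F]^A=Q[g_1,\dots,g_r]$ is a polynomial ring over $Q$. Since $k[F]^A=R+Q_+k[F]^A$, we may choose the $g_i$ in $R$. Then
$$R=Q^L[g_1,\dots,g_r].$$
For an ordinary step this says that $R$ has type $(D,E)$.

For an exceptional step, Proposition~\ref{cores}(iii) shows that the image of $R$ in $k[U]$ is generated by the restrictions of $y^{p^e\varepsilon},g_1,\dots,g_r$. So $k[E]$ has rank $\varepsilon$ over this image, and the remaining degrees of $R$ are $D$. Translations by $U$ commute with $H$, so by Lemma~\ref{flags}(iii) the image is $k[F'']$, for a flag with $F''_j\subseteq E_j$.

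It remains to see that $F''=F'$. Let $l\in F''_j$ with $p^j<p^e\varepsilon$, and let $f\in R$ be homogeneous of degree $p^j$ with restriction $l^{p^j}$. As $F_{e-1}$ vanishes on $[H,V]$, the restriction of $f$ to $[H,V]$ is a $p^e$-th power. Since $\varepsilon\le q^w$, Lemma~\ref{low} shows that it is the $p^e$-th power of an invariant on $C$ of degree less than $\varepsilon$, without constant term. By Proposition~\ref{cores}(iii) it vanishes on $Z$. So $l\in F'_j$, and $k[F'']\subseteq k[F']$. By Lemma~\ref{count}, $k[E]$ has the same rank over both algebras, so they are equal.
\end{proof}

\section{Proofs of main results}
We prove the theorem for a descent that starts from any stable flag. The statement in the introduction is the case $F=\one$, by Proposition~\ref{hyperplane}(ii).

\begin{theorem}
Let $G<\GL(V)$ be a finite pseudo-reflection group and $F$ a $G$-stable flag. Form the cores and expected degrees along a composition series, starting from $F$.

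(i) If all cores are admissible, then $|F|+\delta(F,G)\le\sum_id_i$.

(ii) $k[F]^G$ is polynomial if and only if all cores are admissible and equality holds. In that case its degrees are the $d_i$.
\end{theorem}

\begin{proof}
We use induction on $\dim V$, the case $V=0$ being trivial, and keep the notation of the first step.

Suppose $k[F]^G$ is polynomial. Then so is $k[F]^H$, by Lemma~\ref{serre}. By Proposition~\ref{layer} the first core is admissible and $k[F]^H$ has type $(D,F')$. By Lemma~\ref{descent}, $k[F']^\Gamma$ is polynomial, and its degrees together with $D$ are those of $k[F]^G$. By induction all cores are admissible and the degrees are the $d_i$. Equality in (i) follows from (b).

Now suppose all cores are admissible. If a hyperplane $\Pi$ contains $U$, then $G_\Pi=H_\Pi$ and $K_\Pi=A_\Pi$. If it does not, then $H_\Pi=A_\Pi=1$, and $G_\Pi=K_\Pi$ because every pseudo-reflection lies in $H$ or in $K$. By Proposition~\ref{hyperplane}(ii),
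$$\delta(F,G)=\delta(F,K)+\delta(F,H)-\delta(F,A).$$
We have four inequalities:
\begin{align}
|F|+\delta(F,K)&\le wp^e+|E|+\delta(E,\Gamma),\label{i1}\\
\delta(F,H)-\delta(F,A)&\le p^e\delta_C,\label{i2}\\
\delta(E,\Gamma)&\le\delta(F',\Gamma),\label{i3}\\
\Sigma D+|F'|+\delta(F',\Gamma)&\le\textstyle\sum_id_i.\label{i4}
\end{align}
They come, in order, from Proposition~\ref{hyperplane}(iii), from Lemma~\ref{sub} for $Q\subseteq k[F]$, from Proposition~\ref{hyperplane}(ii), and from the induction hypothesis. Adding them and using Lemma~\ref{count} gives (i).

Suppose equality holds in (i), hence in all four inequalities. By (\ref{i4}) and induction, $k[F']^\Gamma$ is polynomial. By (\ref{i3}) and Lemma~\ref{sub}, so is $k[E]^\Gamma$. By (\ref{i1}) and Proposition~\ref{hyperplane}(iii), so is $k[F]^K$. By Lemma~\ref{serre}, so is $k[F]^A$.

Equality in (\ref{i2}) now reads $\delta(k[F]^A,L)=\delta(Q,L)$, and Lemma~\ref{sub} gives $k[F]^A=Q\cdot k[F]^H$. So $k[F]^H$ has type $(D,F')$ by Proposition~\ref{layer}. Finally, equality in (i) and in (\ref{i4}) gives the equality required in Lemma~\ref{descent}. Hence $k[F]^G$ is polynomial.
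\end{proof}

\begin{proof}[Proof of Corollary 1]
Let $V_i=\langle v_1,\dots,v_i\rangle$, let $x_1,\dots,x_n$ be the dual basis, and put $F^{(i)}=(\one*B_n*\cdots*B_{i+1})|V_i$. Let $e_i$ be least with $x_i|V_i\in F^{(i)}_{e_i}$. In the group induced on $V_i$, the pointwise stabilizer of $V_{i-1}$ consists of the maps $v\mapsto v+x_i(v)b$ with $b\in B_i$. Apply Proposition~\ref{hyperplane}(i) and Lemma~\ref{descent} for $i=n,\dots,1$. We get $n+\delta(G)\le\sum_ip^{e_i}$, with equality if and only if the action is coregular, and then the degrees are the $p^{e_i}$.

Since $x_i$ vanishes on $B_i,\dots,B_2$, the number $e_i$ is also the least $e$ with $x_i|V_i\in(F|V_i)_e$. So passing from $F|V_i$ to $F|V_{i-1}$ removes the weight $p^{e_i}$. Hence the $p^{e_i}$ are the weights of $F$.
\end{proof}

\begin{proof}[Proof of Corollary 2]
By Serre's theorem and ours, each composition factor of a coregular module is the irreducible quotient of an admissible module. The quotient in (II) is the natural module of $\SL_2(q)$, which is coregular. Conversely, (I) and (III) are coregular by Proposition~\ref{cores}.
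\end{proof}

\begin{example}
The group at the end of \cite{BroerA} acts on $k^4$, with $p=2$. It is generated by the transvections that add to $v$ the vectors $x_1(v)v_3$, $x_2(v)v_4$ and $(x_1+x_2)(v)(v_3+v_4)$, and $\delta(G)=3$. Order the basis as $v_4,v_3,v_2,v_1$. The flag of Corollary~1 is $\one*(\F_2v_3)*(\F_2v_3+\F_2v_4)$, with weights $1,1,2,4$. As $3<8-4$, the action is not coregular.
\end{example}

\begin{example}
Coregular groups can vary in continuous families. Let $p=2$ and $r\ge4$, and let $\lambda_1=0,\lambda_2,\dots,\lambda_r\in k$ be distinct. Let $U$ be spanned by $u_1,\dots,u_r$, subject only to $\sum u_i=\sum\lambda_iu_i=0$. Put $V=U\oplus k^2$, with coordinates $x,x'$ on $k^2$. The $r$ transvections $v\mapsto v+(x+\lambda_ix')(v)u_i$ generate a group of order $2^{r-1}$, with $\delta(G)\ge r$.

Use a composition series through $U\subset\ker x$. The two non-zero groups in Corollary~1 are $\F_2u_1$ and $\sum_i\F_2\lambda_iu_i$. The weights are $1,1,4$, together with $2$ taken $r-3$ times. So $|F|-n=r$, and the action is coregular for every choice of the $\lambda_i$.
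\end{example}

\begin{example}
Let $p$ be odd, $p\mid m$ and $m\ge5$. Let $G$ consist of the maps $(v,t)\mapsto(\sigma v+tb,t)$ of $k^m\oplus k$, where $\sigma\in\Sg_m$ and $b\in\F_p^m$ has coordinate sum zero. The first two steps each give the degree $1$, and leave on $\{\sum x_i=0\}\subset k^m$ the flag all of whose weights are $p$. The third step is exceptional, with core (I) and $e=1$. The expected degrees are $1,1,2p,3p,\dots,mp$.

The hyperplane $t=0$ contributes $(p-1)(m-1)$ to $\delta(G)$. Each of the $p\binom m2$ hyperplanes $x_i-x_j=ct$, with $c\in\F_p$, contributes $1$. The total is $\sum(d_i-1)$, so the action is coregular.
\end{example}

\begin{thebibliography}{99}
\bibitem{AY} T. Abe and M. Yoshinaga, {\em Free arrangements and coefficients of characteristic polynomials}, Math. Z. 275 (2013), 911--919.
\bibitem{Benson} D. J. Benson, {\em Polynomial invariants of finite groups}, London Math. Soc. Lecture Note Ser. 190, Cambridge Univ. Press, 1993.
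\bibitem{Braun} A. Braun, {\em $p$-groups and the polynomial ring of invariants question}, arXiv:2011.12914.
\bibitem{Broer2005} A. Broer, {\em The direct summand property in modular invariant theory}, Transform. Groups 10 (2005), 5--27.
\bibitem{BroerA} A. Broer, {\em Invariant theory of abelian transvection groups}, arXiv:0709.0712.
\bibitem{BroerS} A. Broer, {\em On Chevalley--Shephard--Todd's theorem in positive characteristic}, arXiv:0709.0715.
\bibitem{Chen} Y. Chen, {\em The Kemper--Malle conjecture and isolated linear quotient singularities}, arXiv:2610.29849.
\bibitem{DK} H. Derksen and G. Kemper, {\em Computational invariant theory}, Encyclopaedia Math. Sci. 130, Springer, 2002.
\bibitem{Hironaka} H. Hironaka, {\em Additive groups associated with points of a projective space}, Ann. of Math. 92 (1970), 327--334.
\bibitem{JP} W. Jones and B. Parshall, {\em On the 1-cohomology of finite groups of Lie type}, Proceedings of the Conference on Finite Groups (Park City, 1975), Academic Press, 1976, 313--328.
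\bibitem{KM} G. Kemper and G. Malle, {\em The finite irreducible linear groups with polynomial ring of invariants}, Transform. Groups 2 (1997), 57--89.
\bibitem{LS} P. S. Landweber and R. E. Stong, {\em The depth of rings of invariants over finite fields}, Lecture Notes in Math. 1240, Springer, 1987, 259--274.
\bibitem{MS} U. Meierfrankenfeld and B. Stellmacher, {\em The general FF-module theorem}, J. Algebra 351 (2012), 1--63.
\bibitem{Nakajima} H. Nakajima, {\em Regular rings of invariants of unipotent groups}, J. Algebra 85 (1983), 253--286.
\end{thebibliography}

\end{document}
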